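# Modularity of Donaldson–Thomas invariants of irreducible surfaces in Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the S-duality conjecture for sheaves supported on an ample linear system of integral surfaces in a Calabi–Yau threefold. We assume that the general member is smooth and that a dimension inequality, which always holds weakly, is strict. No condition is placed on the singularity types, so the surfaces may be non-normal and the local monodromy may be infinite. In particular, the conjecture holds for the primitive divisor class on all thirteen hypergeometric Calabi–Yau threefolds.

## 1. Introduction

### 1.1. The conjecture

Let $X$ be a smooth complex projective threefold with $K_X\cong\mathcal O_X$ and $H^1(\mathcal O_X)=0$. Let $L$ be an ample line bundle with $B=|L|\cong\mathbb P^p$, and suppose that every member $S_b$ is integral. A pure two-dimensional sheaf $F$ with determinant $L$ is then a rank one torsion-free sheaf on some $S_b$, so it is stable.

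Give $\Gamma=H^2(X,\mathbb Z)/\mathrm{tors}$ the form $(a,a')=a\,a'L$, and extend it to $\Gamma^\vee=H^4(X,\mathbb Z)/\mathrm{tors}$. The Chern character of $F$ is recorded by
$$\beta=\mathrm{ch}_2(F)+\tfrac12L^2\in\Gamma^\vee,\qquad m=p+1+\tfrac12(\beta,\beta)-\tfrac12\beta\cdot L-\chi(F).$$
Let $\mathrm{DT}(\beta,m)$ be the degree of the virtual class of the moduli space of these sheaves [Th]. Put $c=L^3+c_2(X)L$, $\mathbf e(x)=e^{2\pi ix}$, $q=\mathbf e(\tau)$, and
$$Z_\beta(\tau)=\sum_m\mathrm{DT}(\beta,m)\,q^{m-c/24}.$$
This depends only on the class of $\beta$ in $\Gamma^\vee/\Gamma$. The $Z_\beta$ are the coefficients in the theta decomposition of the series studied by Toda [To].

The S-duality conjecture [MSW, GSY, DM] predicts that $(Z_\beta)$ is a weakly holomorphic vector-valued modular form. The law under $\tau\mapsto\tau+1$ is clear from the definition of $m$. The content of the conjecture is convergence together with
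$$Z_\beta(-1/\tau)=\frac{(-1)^p(-i\tau)^{-1-b_2(X)/2}}{\sqrt{|\Gamma^\vee/\Gamma|}}\sum_{\beta'\in\Gamma^\vee/\Gamma}\mathbf e(-(\beta,\beta'))\,Z_{\beta'}(\tau).\tag{1}$$

### 1.2. Previous results

Toda [To] showed that such series change by a Jacobi form under flops. For fibre classes of K3 fibrations, which are not ample, modularity follows from Noether–Lefschetz theory [GS, BC]. Maulik suggested a similar approach to ample classes; see [FT]. There is strong numerical evidence for ample classes in [A1, A2].

The strongest previous result we know for an ample class is in Sheshmani's recent preprints [She], which give a proof for the hyperplane class of the quintic. That proof computes Behrend functions at singularities of types $A_n$ and $D_4$. Its inputs include that all members have simple singularities and that the family is versal. We do not use these results.

### 1.3. New results

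Let $r:\tilde S_b\to S_b$ be a resolution, and put $g(b)=h^0(K_{\tilde S_b})\le p$. One always has $\dim\{b:g(b)=k\}\le k$ (Lemma 6.1). Our hypothesis is that this is strict for $k<p$:
$$\dim\{b\in B:g(b)=k\}<k\qquad\text{for }0\le k<p.\tag{G}$$
The empty set has dimension $-\infty$. If all members have rational singularities, (G) holds trivially.

**Theorem A.** *Suppose that every member of $|L|$ is integral, the general member is smooth, and (G) holds. Then*
$$Z_\beta(\tau)=\eta(\tau)^{-c}\sum_{k\ge0}\mathrm{NL}(\beta,k)\,q^k,$$
*where $\mathrm{NL}(\beta,k)$ are the Noether–Lefschetz numbers defined in §2. The sums on the right form a holomorphic vector-valued modular form of weight $(c-2-b_2(X))/2$, and the S-duality conjecture (1) holds.*

**Theorem B.** *The S-duality conjecture (1) holds for $L=\mathcal O(1)$ on every smooth member of the thirteen hypergeometric families*
$$X_5,\ X_6,\ X_8,\ X_{10},\ X_{3,3},\ X_{4,2},\ X_{4,3},\ X_{4,4},\ X_{6,2},\ X_{6,4},\ X_{6,6},\ X_{3,2,2},\ X_{2,2,2,2}.$$

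These are the weighted complete intersections of [A1, Table 1]. To our knowledge, the twelve cases other than the quintic are new. Since the weight is negative, each series is determined by its finitely many polar coefficients.

Non-rational singularities cannot be avoided here. On any smooth $X_{2,2,2,2}$, the second fundamental form $\mathcal O(-2)^4\to\mathrm{Sym}^2\Omega_X$ has degeneracy class $c_3(\mathrm{Sym}^2\Omega_X-\mathcal O(-2)^4)$ of degree $6016$. So some hyperplane section has a point of multiplicity at least three.

We also obtain the entropy formula of [MSW].

**Corollary C.** *In the situation of either theorem, $\log|\mathrm{DT}(\beta,m)|\sim2\pi\sqrt{cm/6}$ as $m\to\infty$ through its allowed values.*

We do not remove (G) in general. Nor do we treat reducible classes, for which mock modularity is predicted.

### 1.4. Method

The cotangent space of $B$ at $b$ is $H^2(\mathcal O_{S_b})$, which parametrizes gerbes on $S_b$. We embed the moduli space in a formal moduli space of twisted sheaves and push its virtual structure sheaf forward to the space of gerbes. Only the generic multiplicities of this direct image affect the invariant. By (G), they can be computed on smooth surfaces (§§4–5).

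The resulting cycles are those of the extended locus of Hodge classes introduced by Schnell [Sc], following Clemens. Under (G) we construct them directly (§2). To prove modularity, we perturb the Hodge decomposition so that the Kudla–Millson theta form [KM] vanishes identically near the discriminant (§3).

The hypotheses of Theorem A are in force in §§2–5.

## 2. Noether–Lefschetz cycles

Let $\pi:\mathcal S\to B$ be the universal divisor and $B^\circ$ the locus of smooth members. Kodaira vanishing and the ideal sequence of $\mathcal S$ give
$$H^1(\mathcal O_{S_b})=0,\qquad V:=R^2\pi_*\mathcal O_{\mathcal S}\cong\Omega_B.$$
Choose a Whitney stratification $B=B_1\sqcup\dots\sqcup B_N$ by smooth connected varieties, ordered by dimension, with $B_N=B^\circ$. We may assume that over each stratum $R^2\pi_*\mathbb Z$ is locally constant and the $\tilde S_b$ form a smooth projective family. Let $g_l$ be the value of $g$ on $B_l$. By (G),
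$$\dim B_l<g_l\qquad(l<N).\tag{2}$$

### 2.1. Hodge norms

Let $A_b\subset H^2(S_b,\mathbb R)$ be the orthogonal complement of $H^2(X,\mathbb R)$ for the intersection form. These spaces are the stalks of a constructible sheaf $A$. For $b$ near $z$, the specialization map $A_z\to A_b$ preserves the form.

For $u\in A_b$, write $r^*u=u^++u^-$, with $u^+$ of type $(2,0)+(0,2)$ and $u^-$ of type $(1,1)$. By the Hodge index theorem, $|u^\pm|^2:=\pm(u^\pm,u^\pm)$ defines norms on these components, and
$$(u,u)=|u^+|^2-|u^-|^2.$$

Let $A_b^+$ be the space of all real classes of type $(2,0)+(0,2)$ on $\tilde S_b$. It has dimension $2g(b)$. Such classes vanish on curves, so they come from the compactly supported cohomology of the locus where $r$ is an isomorphism. Hence $A_b^+\subset r^*A_b$.

For $\xi\in V_b$, let $\xi^+\in A_b^+$ be the class with $(0,2)$-part $r^*\xi$. The map $R^2\pi_*\mathbb R\to V$ sends a local section $u$ to a holomorphic section $u^{0,2}$, and $(u^{0,2})^+=u^+$.

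**Lemma 2.1.** *Let $b_\nu\to z$, and let $\xi_\nu\in V_{b_\nu}$ converge to $\xi\in V_z$.*

1. *$\limsup|\xi_\nu^+|\le|\xi^+|$.*
2. *For $u\in A_z$, we have $|u^\pm|_{b_\nu}\to|u^\pm|_z$.*
3. *If $w\in A_z$ and $w^+=\xi^+$, then $|\xi_\nu^+-w^+|_{b_\nu}\to0$.*

*Proof.* We have $V_b^*=H^0(\omega_{S_b})$. The transpose of $r^*$ is the inclusion of $H^0(K_{\tilde S_b})$, which is the subspace of forms that are square integrable on the smooth locus. So, up to a universal constant,
$$|\xi^+|=\sup\Big\{|\langle\xi,\omega\rangle|:\int_{S_b^{\rm reg}}\omega\wedge\bar\omega\le1\Big\}.$$
By Fatou's lemma, the integral is lower semicontinuous on the total space $V^*$. It is positive for $\omega\ne0$. The unit balls therefore form a compact subset of $V^*$, which gives part 1. Part 3 follows by applying part 1 to $\xi_\nu-w^{0,2}(b_\nu)$.

For part 2, write $u=u'+u''$ with $r^*u'=u^+$ and $r^*u''=u^-$ at $z$. By part 1, both $|u''^+|_{b_\nu}$ and
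$$|u'^-|_{b_\nu}^2=|u'^+|_{b_\nu}^2-(u',u')$$
tend to zero. Thus $|u^+|^2_{b_\nu}\to(u',u')=|u^+|_z^2$. The claim for $u^-$ follows because $(u,u)$ is constant. ∎

### 2.2. Limits of integral classes

For $b\in B^\circ$ and $\gamma\in H^2(S_b,\mathbb Z)$, let $\beta(\gamma)\in\Gamma^\vee$ be the pushforward of $\gamma$, and let $\gamma_0$ be its projection to $A_b$. Put $\gamma^\pm=\gamma_0^\pm$ and $k(\gamma)=-\frac12(\gamma_0,\gamma_0)$. Then
$$|\gamma^-|^2=2k(\gamma)+|\gamma^+|^2.\tag{3}$$
Define
$$\Sigma=\{\xi\in V_z:\ z\notin B^\circ,\ \xi^+=u^+\text{ for some rational }u\in A_z\}.$$
Over $B_l$, the map $\xi\mapsto\xi^+$ is a surjection of smooth bundles whose kernel has real rank $2(p-g_l)$. By (2), $\Sigma$ is a countable union of manifolds of real dimension at most $2p-2$.

**Lemma 2.2.** *Let $b_\nu\in B^\circ$ tend to $z\notin B^\circ$, and let $\xi_\nu\in V_{b_\nu}$ tend to $\xi$. Suppose there are $\gamma_\nu\in H^2(S_{b_\nu},\mathbb Z)$ with $k(\gamma_\nu)$ bounded above and $|\gamma_\nu^+-\xi_\nu^+|\to0$. Then $\xi\in\Sigma$.*

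*Proof.* By Lemma 2.1 and (3), the norms $|\gamma_\nu^\pm|$ are bounded. Hence so are the functionals $(\gamma_\nu,\cdot)$ on $A_z$. They are integral, so we may assume that they are all equal. This functional kills $\ker r^*$, by Lemma 2.1(2). It is therefore $(u_0,\cdot)$ for some rational $u_0\in A_z$.

Choose $w\in A_z$ with $w^+=\xi^+$. If $u\in A_z$ has $u^-=0$ at $z$, then at $b_\nu$ we have
$$(\gamma_\nu-w,u)=(\gamma_\nu^+-w^+,u^+)+(\gamma_\nu^--w^-,u^-)\longrightarrow0,$$
by Lemma 2.1. Thus $(u_0-w,u)=0$ for all such $u$, which means $u_0^+=\xi^+$. ∎

Let $E_{\beta,k}\to B^\circ$ be the covering space of classes $\gamma$ with $\beta(\gamma)=\beta$ and $k(\gamma)=k$. Define
$$s:E_{\beta,k}\to V|_{B^\circ},\qquad s(\gamma)=\gamma^{0,2}.$$
By (3), this holomorphic map is proper. Its image is locally a finite union of graphs. By Lemma 2.2, the limit points of the image over $B\setminus B^\circ$ lie in $\Sigma$.

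Shiffman's theorem [Shi] says that a purely $p$-dimensional analytic set extends analytically across a closed set of Hausdorff $(2p-1)$-measure zero. So the closure of $s_*[E_{\beta,k}]$ is an analytic $p$-cycle $\Lambda_{\beta,k}$ in $V$. We define
$$\mathrm{NL}(\beta,k)=\Lambda_{\beta,k}\cdot[B],$$
its intersection number with the zero section. For $k<0$, the cycle misses the zero section, by Lemma 2.1(1) and (3).

Fix a smooth section $\xi$ of $V$ that misses $\Sigma$; it exists by transversality. Intersecting with its graph shows that $\mathrm{NL}(\beta,k)$ is the Euler number of the section $\gamma^+-\xi^+$ on $E_{\beta,k}$. This section has compact zero set.

## 3. Modularity of the Noether–Lefschetz numbers

### 3.1. Perturbing the positive subspaces

Choose smooth tubular retractions $\varrho_l:U_l\to B_l$ such that $\varrho_j\varrho_l=\varrho_j$ near $B_l\cap U_j$ for $j<l$ [Ma, §7]. After shrinking $U_l$, specialization gives a map of sheaves $\varrho_l^{-1}(A|_{B_l})\to A|_{U_l}$.

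Suppose given a positive definite smooth subbundle $P_l\subset A|_{B_l}$ and a smooth linear functional $\zeta_l$ on it. We then obtain subspaces $P_l(b)\subset A_b$, with functionals $\zeta_l$, for all $b\in U_l$.

**Lemma 3.1.** *Let $0<\delta\le\frac12$. After shrinking the $U_l$, there are pairs $(P_l,\zeta_l)$ with $\operatorname{rk}P_l=2g_l$, and neighbourhoods $C_l\subset U_l$ of $B_l$, closed in $B_l\cup\dots\cup B_N$, with the following properties.*

*(i) For $b\in U_l$ and $0\ne u\in P_l(b)$,*
$$|u^-|<\delta|u^+|,\qquad|\zeta_l(u)-(\xi^+,u^+)|<\delta|u^+|.$$

*(ii) For $j<l$, on a neighbourhood of $C_j\cap U_l$ we have $P_j(b)\subset P_l(b)$, and $\zeta_l$ extends $\zeta_j$.*

*Proof.* We use induction on $l$, and first work on $B_l$. Describe $P_l$ as the image of a splitting $\iota:A^+\to A$ of $u\mapsto u^+$, and regard $\zeta_l$ as a functional on $A^+$. Conditions (i) and (ii) are convex in $(\iota,\zeta_l)$. By a partition of unity, it suffices to solve them near each $z\in B_l$.

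Let $j<l$ be maximal with $z\in C_j$. If there is no such $j$, read $P_j=0$ below. Near $z$, condition (ii) for $j$ implies it for all other indices, by induction. It prescribes $(\iota,\zeta_l)$ on the image of $P_j$ in $A^+$. On the orthogonal complement, choose a smooth splitting with $\iota(x)^-=0$, and put $\zeta_l=(\xi^+,\cdot)$. Then (i) holds.

By Lemma 2.1, (i) persists on a neighbourhood of $B_l$. So does (ii), because $\varrho_j\varrho_l=\varrho_j$ and specialization maps compose. Shrink $U_l$ accordingly and choose $C_l$. ∎

Put $P=P_N$. It is a maximal positive subbundle of the flat bundle $A|_{B^\circ}$, oriented by $P\cong A^+\cong V$. Let $\zeta$ be the section of $P$ dual to $\zeta_N$, and let $\gamma_P$ be the projection of $\gamma_0$ to $P$.

**Lemma 3.2.** *Fix $k_0$. If $\delta$ is small enough, then for all $k\le k_0$ the section $\gamma_P-\zeta$ on $E_{\beta,k}$ has compact zero set and Euler number $\mathrm{NL}(\beta,k)$.*

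*Proof.* Identify $P$ with $A^+$ by the transpose of $\iota$. By (i), our section differs from $\gamma^+-\xi^+$ by a term of norm at most $\delta(|\gamma^-|+1)$.

At any zero of the linear homotopy between the two sections, we therefore have $|\gamma^+-\xi^+|\le\delta(|\gamma^-|+1)$. Since $|\xi^+|$ is bounded on $B$, equation (3) gives $|\gamma^+-\xi^+|\le C\delta$, with $C$ independent of $\delta$. For small $\delta$, Lemma 2.2 confines all such points to a compact subset of $B^\circ$, because $\xi$ misses $\Sigma$. So the homotopy has compact zero set. ∎

### 3.2. The theta form

The relation between Thom forms and the Kudla–Millson form is known [Ga, Br]. We recall the computation because we need its exact shape.

Give $P$ the connection $\nabla$ obtained by projecting the flat connection. Choose local orthonormal frames $e_a$ of $P$ and $f_\mu$ of $P^\perp$, with $(f_\mu,f_\mu)=-1$. Write
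$$de_a=\nabla e_a+\sum_\mu\omega_{\mu a}f_\mu,\qquad\theta_\mu=\sum_a\omega_{\mu a}e_a.$$
The $\theta_\mu$ commute in the graded algebra of $\bigwedge P$-valued forms. By flatness, the curvature $\frac12\sum(\nabla^2e_a,e_{a'})e_ae_{a'}$ equals $-\frac12\sum\theta_\mu^2$. So the Mathai–Quillen Thom form $U$ [BGV, §1.6] pulls back under a section $x$ to
$$x^*U=(2\pi)^{-p}\Big[\exp\Big(-\tfrac12|x|^2-i\nabla x+\tfrac12\sum\theta_\mu^2\Big)\Big]_{e_1\cdots e_{2p}},\tag{4}$$
where the bracket extracts a coefficient. With $v=\operatorname{Im}\tau$, define a top-degree form on $B^\circ$ by
$$\Theta_\beta(\tau)=\sum_{\beta(\gamma)=\beta}q^{k(\gamma)}\,(\sqrt{4\pi v}\,\gamma_P)^*U.$$

Write $\gamma_0=\gamma_P+\gamma'$, with $\gamma'=\sum\gamma_\mu f_\mu$. Then $\nabla\gamma_P=-\sum\gamma_\mu\theta_\mu$. Let $H(\gamma')=[\exp(i\sum\gamma_\mu\theta_\mu)]_{e_1\cdots e_{2p}}$, a form-valued homogeneous polynomial of degree $2p$. With $\Delta=\sum\partial^2/\partial\gamma_\mu^2$, the summand of $\Theta_\beta$ is
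$$(2v)^p\,\big(e^{-\Delta/8\pi v}H\big)(\gamma')\;\mathbf e\big(\tfrac12\tau|\gamma'|^2-\tfrac12\bar\tau|\gamma_P|^2\big).$$

By the Lefschetz theorem, $\Gamma$ is primitive in the unimodular lattice $H^2(S_b,\mathbb Z)/\mathrm{tors}$. Its orthogonal complement is even, because $K_{S_b}\in\Gamma$. With the sign of the form reversed, this complement has signature $(2w-2p,2p)$, where
$$w=\tfrac12(c-2-b_2(X)).$$
Its discriminant bilinear form is that of $\Gamma^\vee/\Gamma$. The vectors $\gamma_0$ in the sum run through the coset corresponding to $\beta$, each one $|H^2(X,\mathbb Z)_{\rm tors}|$ times.

Thus $\Theta$ is $v^p$ times a Siegel theta series. By [Bo, Theorem 4.1], that series has weight $(w+p,p)$ for the Weil representation. Hence
$$\Theta_\beta(-1/\tau)=\frac{(-1)^p(-i\tau)^w}{\sqrt{|\Gamma^\vee/\Gamma|}}\sum_{\beta'}\mathbf e(-(\beta,\beta'))\,\Theta_{\beta'}(\tau).\tag{5}$$

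### 3.3. Vanishing near the discriminant

**Lemma 3.3.** *Let $(v,\lambda)$ vary along a path with parameter $t\in[0,1]$, and put $x=\sqrt{4\pi v}\,(\gamma_P-\lambda\zeta)$. The form $x^*U$ on $E_{\beta,k}\times[0,1]$ vanishes over the interior of $C_l$, for every $l<N$.*

*Proof.* Choose the frame so that $e_1,\dots,e_{2g_l}$ is a frame of $P_l$ pulled back by $\varrho_l$. Let $\mathcal I$ be the span of $dt$ and $\varrho_l^*T^*B_l$.

For $a\le2g_l$, all components of $de_a$ lie in $\mathcal I$, and the function $(x,e_a)$ is pulled back from $B_l\times[0,1]$. Therefore
$$\omega_{\mu a}\in\mathcal I,\qquad(\nabla x,e_a)=d(x,e_a)-(x,de_a)\in\mathcal I.$$
Every term of (4) thus contains $2g_l$ one-forms from $\mathcal I$. But $\mathcal I$ has rank $2\dim B_l+1<2g_l$, by (2). ∎

**Proposition 3.4.** *The series $\Phi_\beta=\sum_k\mathrm{NL}(\beta,k)q^k$ form a holomorphic modular form satisfying (5). The constant term of $\Phi_\beta$ is nonzero exactly when $\beta\in\Gamma$.*

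*Proof.* By Lemma 3.3, $\Theta_\beta$ has support in a fixed compact subset of $B^\circ$. So $\int_{B^\circ}\Theta_\beta$ satisfies (5). This integral equals $\sum_kI_k(v,0)q^k$, where
$$I_k(v,\lambda)=\int_{E_{\beta,k}}\big(\sqrt{4\pi v}\,(\gamma_P-\lambda\zeta)\big)^*U.$$
Because of the Gaussian factor, the sums over sheets converge locally uniformly with all derivatives. Since $U$ is closed, Lemma 3.3 and Stokes' theorem show that $I_k$ is independent of $(v,\lambda)$.

For $k<0$, the section $\gamma_P$ has no zeros. Taking $\lambda=0$ and $v\to\infty$ gives $I_k=0$. Hence $\int\Theta$ is a holomorphic modular form. Taking instead $\lambda=1$ and $v\to\infty$ localizes the integral at the zeros of $\gamma_P-\zeta$. By Lemma 3.2, $I_k=\mathrm{NL}(\beta,k)$ for $k\le k_0$ if $\delta$ is small.

So for every $k_0$, some holomorphic modular form of this type agrees with $\Phi$ up to order $k_0$. Such forms span a finite-dimensional space, so they all coincide once $k_0$ is large. Their common value is $\Phi$.

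For $k=0$, the section $\gamma_P$ has no zeros on sheets with $\gamma_0\ne0$, so those sheets contribute nothing. Sheets with $\gamma_0=0$ exist exactly when $\beta\in\Gamma$. Each contributes $\int_Bc_p(V)=(-1)^p(p+1)$. ∎

## 4. Twisted sheaves

Fix $(\beta,m)$. Let $M$ be the moduli space and $\rho:M\to B$ the support map. Let $\mathbf M$ be the usual quasi-smooth derived enhancement, obtained by fixing the determinant in the derived Picard scheme and removing scalar automorphisms [STV, §5]. Put $\mathcal O_M^{\rm vir}=\sum(-1)^j[\pi_j\mathcal O_{\mathbf M}]$. Virtual Riemann–Roch in dimension zero [FG] gives
$$\mathrm{DT}(\beta,m)=\chi(B,R\rho_*\mathcal O_M^{\rm vir}).\tag{6}$$

### 4.1. A family of gerbes

Let $Y\subset B\times B^\vee$ be the complement of the incidence divisor. It is affine, and $\varpi:Y\to B$ is an $\mathbb A^p$-bundle. Choose generators $\xi_1,\dots,\xi_d$ of the $\mathcal O(Y)$-module
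$$\Gamma(Y,\varpi^*V)=H^2(\mathcal S_Y,\mathcal O),$$
and represent them by Čech cocycles for an affine cover of $X$. Coherent sheaves on $\mathcal S_Y$ have no $H^3$. So these cocycles lift, order by order, to the formal completion of $X\times Y$ along $\mathcal S_Y$.

Put $\Xi=\operatorname{Spf}\mathbb C[[t_1,\dots,t_d]]$. The cocycle
$$\alpha=\exp\Big(-2\pi i\sum t_a\xi_a\Big)$$
defines a gerbe on the product of that completion with $\Xi$. It is trivial at $t=0$.

Let $T=\operatorname{Spf}R$ be the completion of $Y\times\Xi\times B$ along the embedding $i:Y\to Y\times\Xi\times B$, $y\mapsto(y,0,\varpi(y))$. Let $\mathcal S_T$ be the family pulled back from the last factor. The cocycle $\sum t_a\xi_a$ restricts to $\mathcal S_T$, and its class defines a morphism
$$\sigma:T\to\widehat V$$
to the completion of $V$ along the zero section. Since the $\xi_a$ generate, $\sigma$ is formally smooth.

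Perfect complexes with support on a closed subset depend only on the completion along that subset. We can therefore consider the derived moduli functor, over $Y\times\Xi$, of $\alpha$-twisted perfect complexes $F$ on $X$ that are set-theoretically supported on $S_{\varpi(y)}$ and whose closed fibres belong to $M$.

The determinant of a twisted complex of rank zero is untwisted, and it is canonically trivial off the support. Thus $\det F$ is an ordinary line bundle on $X$. Fix it and remove scalar automorphisms, as for $\mathbf M$. Call the result $\mathbf N$, and its classical truncation $\mathcal N$.

**Lemma 4.1.** *The functor $\mathbf N$ is a derived formal scheme, quasi-smooth of relative virtual dimension zero over $Y\times\Xi$. There is a proper adic morphism $h:\mathcal N\to T$. It identifies $\mathcal N$ with the relative moduli space of twisted rank one torsion-free sheaves on $\mathcal S_T$ with invariants $(\beta,m)$.*

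*Proof.* Twisted perfect complexes are defined by descent, so they have the usual deformation theory, governed by the untwisted complex $R\mathcal Hom_X(F,F)$. Removing scalars removes $\mathrm{Hom}$. Fixing the determinant removes $\mathrm{Ext}^3$, since the trace $\mathrm{Ext}^3(F,F)\to H^3(\mathcal O_X)$ is an isomorphism. The relative tangent complex is therefore
$$\big(\tau^{[1,2]}R\mathrm{Hom}_X(F,F)\big)[1].\tag{7}$$

At $t=0$, the functor is the completion of $Y\times\mathbf M$ along $Y\times_BM$. So $\mathbf N$ is a formal deformation of this derived formal scheme (see [Lu, Chapters 17–18] for the formalism). Locally the latter is the derived zero locus of $n$ functions in $n$ relative coordinates. On an affine open set, the coordinates and equations lift order by order in $t$. By Nakayama's lemma, they present $\mathbf N$ in the same way.

For a classical family $F$, the divisor $\mathrm{Div}\,F$ of Knudsen–Mumford [KnM] depends only on the local isomorphism class of $F$. It is therefore defined in the twisted case and gives a morphism to $B$. This defines $h$.

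On a fibrewise dense open subset of its support, $F$ is a line bundle on $\mathrm{Div}\,F$. By flatness and purity, that subset contains all associated points of $F$. Hence $F$ is a sheaf on $\mathrm{Div}\,F$. Conversely, a flat family of rank one torsion-free sheaves on a family of divisors has that family as its $\mathrm{Div}$.

Finally, $\mathcal N\times_TY=Y\times_BM$. So $h$ is adic and proper. ∎

### 4.2. Reduction to generic multiplicities

The sheaves $\pi_j\mathcal O_{\mathbf N}$ are locally Koszul homology sheaves. They are coherent and vanish for large $j$. By properness, their cohomology groups are finite $R$-modules. Define
$$\mathcal G=\sum_{a,j}(-1)^{a+j}\big[H^a(\mathcal N,\pi_j\mathcal O_{\mathbf N})\big]\in G_0(R).$$

Restrict this class first to $t=0$. By the theorem on formal functions, the result is the completion of $\mathcal O_Y\boxtimes R\rho_*\mathcal O_M^{\rm vir}$. Restricting further to the graph of $\varpi$ gives
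$$i^*\mathcal G=\varpi^*R\rho_*\mathcal O_M^{\rm vir}.\tag{8}$$
All these restrictions are derived.

Let $\mathcal O_{\beta,k}$ be the direct sum, with multiplicities, of the structure sheaves of the components of $\Lambda_{\beta,k}$. By GAGA on the infinitesimal neighbourhoods of $B$, it defines a coherent sheaf on $\widehat V$. Let $\chi_n$ be the Euler number of $\mathrm{Hilb}^n(S_b)$ for $b\in B^\circ$.

**Proposition 4.2.** *The modules defining $\mathcal G$ have support of codimension at least $p$. The alternating sum of their codimension $p$ cycles is the cycle of $\sum_{n\ge0}\chi_n\,\sigma^*\mathcal O_{\beta,m-n}$.*

We prove this in §5.

*Proof of Theorem A.* Let $G$ be a finite $R$-module with support of codimension greater than $p$. We claim that $i^*[G]=0$.

The associated graded module of $G$ along $Y$ is a sheaf on the normal bundle of $Y$, again with support of codimension greater than $p$. Its derived restriction to $Y$ has class $i^*[G]$. The normal bundle has the same Chow groups as $\mathbb P^p$, and these vanish in codimension greater than $p$. So the class of the graded module is zero, which proves the claim.

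Proposition 4.2 and (8) now give
$$\varpi^*R\rho_*\mathcal O_M^{\rm vir}=\varpi^*\sum_n\chi_n\,0^*[\mathcal O_{\beta,m-n}],$$
where $0$ is the zero section of $V$. The map $\varpi^*$ is an isomorphism on $K$-theory.

The leading term of $\mathrm{ch}(\mathcal O_{\beta,k})$ is the class of $\Lambda_{\beta,k}$ [AH]. So Riemann–Roch gives $\chi(B,0^*[\mathcal O_{\beta,k}])=\mathrm{NL}(\beta,k)$. By (6),
$$\mathrm{DT}(\beta,m)=\sum_{n\ge0}\chi_n\,\mathrm{NL}(\beta,m-n).$$
A smooth $S_b$ has Euler number $c$, so $\sum\chi_nq^{n-c/24}=\eta^{-c}$ by Göttsche's formula [Gö]. Proposition 3.4 and the law $\eta(-1/\tau)=\sqrt{-i\tau}\,\eta(\tau)$ give (1). ∎

## 5. Proof of Proposition 4.2

Put $K=\mathbb C((z))$. Base change $T$ and $\mathcal N$ to $\mathbb C[[z]]$, and let $\mathsf T$ and $\mathsf N$ be their rigid generic fibres [dJ, §7.1]. Their points are formal arcs, that is, maps from $\operatorname{Spf}\mathbb C[[z^{1/e}]]$. When considering a single point, we rename the uniformizer $z$.

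The map $h:\mathsf N\to\mathsf T$ is proper, and $\sigma:\mathsf T\to V_K^{\rm an}$ is smooth. By flat base change, coherent direct images commute with passage to the generic fibre.

Every maximal ideal of $R$ is a point $y\in Y$. At the corresponding constant arc, the map $R_y\to\mathcal O_{\mathsf T,y}$ is faithfully flat. We may therefore check supports and multiplicities on $\mathsf T$. A universal twisted sheaf $F$ exists étale locally on $\mathsf N$.

### 5.1. The support

We use the following observation twice. Let $S'$ be a smooth projective surface over $K$.

> $(*)$ If $S'^{\rm an}\times\operatorname{Sp}K[\epsilon]$, with $\epsilon^2=0$, carries a line bundle twisted by $\alpha_0(1+\epsilon\xi')$, where $\alpha_0$ is pulled back from $S'^{\rm an}$, then $\xi'=0$ in $H^2(\mathcal O_{S'})$.

To see this, divide the line bundle by the constant extension of its restriction to $\epsilon=0$. The result is a $(1+\epsilon\xi')$-twisted deformation of $\mathcal O$. Its transition functions exhibit $\xi'$ as a coboundary.

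**Lemma 5.1.** *For a point $b$ of $(B_l)_K^{\rm an}$, the set $h(\mathsf N_b)$ has codimension at least $g_l$ in the fibre $\mathsf T_b$. Consequently $h(\mathsf N)$ has codimension at least $p$, and its part over $B\setminus B^\circ$ has codimension greater than $p$.*

*Proof.* Let $\mathsf W$ be étale over the smooth locus of a reduced irreducible component of $\mathsf N_b$, and assume that it carries $F$. The space $\tilde S_b\times\mathsf W$ is smooth, so $(r^*F)^{\vee\vee}$ is a twisted line bundle on it.

By $(*)$, the map $r^*\sigma h:\mathsf W\to H^2(\mathcal O_{\tilde S_b})$ has zero derivative. Each component of $\mathsf N_b$ therefore maps into a fibre of the smooth map $r^*\sigma:\mathsf T_b\to H^2(\mathcal O_{\tilde S_b})$. These fibres have codimension $g_l$.

The part of $h(\mathsf N)$ over $B_l$ thus has codimension at least $p-\dim B_l+g_l$. Now use (2). ∎

### 5.2. Sheaves over an arc

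Let $a$ be a point of $\mathsf T$ over $B^\circ$, and write $\sigma(a)=(b(z),\xi(z))$. It gives a formal family $\widehat{\mathcal S}_a$ over $\mathbb C[[z]]$, with a gerbe. The generic fibre is smooth and the special fibre is integral. The total space is Cohen–Macaulay and regular in codimension one, hence normal.

**Lemma 5.2.** *The lifts of $a$ to $\mathcal N$ correspond to pairs $(G,W)$ of the following kind. The subscheme $W$ of the generic fibre has finite length $n$. The sheaf $G$ is a twisted reflexive sheaf of rank one on $\widehat{\mathcal S}_a$, whose special fibre has invariants $(\beta,m-n)$.*

*Proof.* Given $F$, put $G=F^{\vee\vee}$. The map $F/zF\to G/zG$ is generically an isomorphism, and its source is torsion-free. It is therefore injective, so $G/F$ is flat over $\mathbb C[[z]]$. The support of $G/F$ has codimension at least two, so it is finite over $\mathbb C[[z]]$. Since $G$ is invertible on the generic fibre, such quotients correspond to subschemes $W$.

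Conversely, a reflexive $G$ satisfies Serre's condition $S_2$, so $G/zG$ is torsion-free. The kernel $F$ of a finite flat quotient of rank $n$ has special fibre of colength $n$ in $G/zG$. ∎

Let $d_k(a)$ be the number of such sheaves $G$ with invariants $(\beta,k)$, allowing finite extensions of $K$.

**Lemma 5.3.** *Suppose that $b(z)$ is polynomial in an affine chart, and that the arc $\sigma(a)$ is not contained in the singular locus of the support of $\Lambda_{\beta,k}$. Then $d_k(a)$ is the multiplicity of the component of $\Lambda_{\beta,k}$ containing $\sigma(a)$. It is zero if there is no such component.*

*Proof.* Pull $\mathcal S$ back by $b$ and take a resolution $r:\mathcal X\to b^*\mathcal S$. Work over a small disc, so that $r$ is an isomorphism away from the special fibre $\mathcal X_0$. Let $\mathcal X^*=\mathcal X\setminus\mathcal X_0$.

The operations $G\mapsto(r^*G)^{\vee\vee}$ and $\mathcal L\mapsto(r_*\mathcal L)^{\vee\vee}$ identify twisted reflexive sheaves of rank one with twisted line bundles on the completion $\widehat{\mathcal X}$, modulo divisors supported on $\mathcal X_0$.

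By Kollár's torsion-freeness theorem [Ko1] and duality, the higher direct images of $\mathcal O_{\mathcal X}$ on the disc are free. In particular, $H^1(\mathcal O)$ vanishes on each thickening $\{z^n=0\}$. The exponential sequence and GAGA on these thickenings identify twisted line bundles with the classes
$$\kappa\in H^2(\mathcal X_0,\mathbb Z)=H^2(\mathcal X,\mathbb Z)\quad\text{such that}\quad\kappa^{0,2}=r^*\xi.$$
Indeed, logarithms of the transition functions have coboundary equal to an integral cocycle minus $r^*\xi$. Note that this equation forces $\xi(z)$ to converge.

Now consider the exact sequence
$$H_4(\mathcal X_0,\mathbb Z)\to H^2(\mathcal X,\mathbb Z)\to H^2(\mathcal X^*,\mathbb Z)\to H_3(\mathcal X_0,\mathbb Z).$$
The smooth fibres have $H^1=0$, so the third group is the group of monodromy-invariant classes $\gamma$. By the local invariant cycle theorem, the middle map has finite cokernel. The last group is torsion-free, since it embeds in $H^1$ of the smooth locus of $(\mathcal X_0)_{\rm red}$. So the middle map is surjective, and its kernel is generated by the components of $\mathcal X_0$.

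It follows that the sheaves $G$ correspond to the invariant integral classes $\gamma$ with $\gamma^{0,2}=\xi$ on the punctured disc.

We check the numerical invariants. The complexes $G$ and $Rr_*\mathcal L$ differ by sheaves killed by a power of $z$. The derived restriction of such a sheaf to $z=0$ has class zero in $G$-theory. So for $D\in\operatorname{Pic}X$ and small $z\ne0$, Riemann–Roch gives
$$\chi(G|_{z=0}\otimes D)=\int_{[\mathcal X_0]}e^{\kappa+D}\,\mathrm{td}(\mathcal X)=\int_{S_{b(z)}}e^{\gamma+D}\,\mathrm{td}(S_{b(z)}).$$
Thus $G|_{z=0}$ has invariants $(\beta(\gamma),k(\gamma))$.

If $\sigma(a)$ does not lie in $\Lambda_{\beta,k}$, there are no such classes. Suppose that it does. Then $\xi$ converges, being a branch of the analytic curve that $\Lambda_{\beta,k}$ defines over the disc. The multiplicity in question counts the classes $\gamma$ with $\gamma^{0,2}=\xi$ at a very general point of the disc. For these classes the equation holds identically. They form a finite set preserved by monodromy, so they all become invariant after a finite base change. ∎

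### 5.3. The multiplicity

Let $\mathsf D$ be the union of $h(\mathsf N)$ and the supports of the sheaves $\sigma^*\mathcal O_{\beta,m-n}$. Let $\mathsf C$ be a component of $\mathsf D$ of codimension $p$.

By Lemma 5.1 and the construction of $\Lambda_{\beta,k}$, a dense open subset of $\mathsf C$ lies over $B^\circ$, with fibres of dimension at most $\dim\mathsf C-p$. So $\mathsf C\to B_K^{\rm an}$ is generically smooth. Shrink $\mathsf T$ around a general point of $\mathsf C$. We may then assume that $\mathsf D=\mathsf C$, that $\mathsf C$ is smooth over $B^\circ$, and that $\sigma(\mathsf C)$ avoids the singular loci in Lemma 5.3.

The surfaces over $\mathsf T$ are now smooth. Hence $F=\mathcal L\otimes I_W$, for a twisted line bundle $\mathcal L$ and a flat family of finite subschemes $W$ [Ko2, Lemma 6.13]. Let $\mathsf N_n$ be the locus where $W$ has length $n$. We obtain a proper map
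$$\psi:\mathsf N_n\to\mathrm{Hilb}^n(\mathcal S_{\mathsf T}/\mathsf T).$$

The kernel of $dh$ is $\mathrm{Ext}^1_{S_b}(F,F)=T_W\mathrm{Hilb}^n(S_b)$. So $\psi$ is unramified, and hence finite. By $(*)$, a vector in the image of $dh$ that maps to zero in $TB$ also maps to zero under $d\sigma$. Therefore
$$\dim T_F\mathsf N_n\le2n+\dim\mathsf T-p.\tag{9}$$

By Lemma 5.2, the fibre of $\psi$ over $(a,W)$ has $d_{m-n}(a)$ geometric points, independently of $W$. After shrinking again, this number is a constant $d_{m-n}$ on $\mathsf C$.

The space $\mathsf H=\mathrm{Hilb}^n(\mathcal S_{\mathsf C}/\mathsf C)$ is smooth. The finite unramified map $\psi^{-1}\mathsf H\to\mathsf H$ has fibres of constant length, so it is étale. Now $\psi^{-1}\mathsf H$ has the same support as $\mathsf N_n$, and its dimension is the right side of (9). Hence $\mathsf N_n$ itself is smooth, and it is finite étale of degree $d_{m-n}$ over $\mathsf H$.

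By the implicit function theorem, $\mathsf C$ has a point whose image $b(z)$ is polynomial. Lemma 5.3 then identifies $d_{m-n}$ with the multiplicity of $\sigma^*\mathcal O_{\beta,m-n}$ along $\mathsf C$.

It remains to compute the virtual structure sheaf. Since $\mathsf N_n$ is smooth, the Koszul homology sheaves are $\bigwedge^j\mathrm{Ob}^\vee$, where the obstruction bundle $\mathrm{Ob}$ has rank $2n$. Let $\mathsf P$ be a fibre of $\mathsf N_n\to\mathsf C$, and let $S$ be the corresponding surface. The normal bundle of $S$ is $K_S$, so there is a triangle
$$R\mathrm{Hom}_S(I_W,I_W)\to R\mathrm{Hom}_X(F,F)\to R\mathrm{Hom}_S(I_W,I_W\otimes K_S)[-1].$$

Work in $K^0(\mathsf P)$ modulo trivial bundles. The first term is $-T_{\mathsf P}$. By Serre duality, the third is $T_{\mathsf P}^*$. So (7) has class $T_{\mathsf P}-T^*_{\mathsf P}$, and $\mathrm{Ob}|_{\mathsf P}$ has class $T_{\mathsf P}^*$. The space $\mathsf P$ is projective by rigid GAGA, and Riemann–Roch gives
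$$\sum_j(-1)^j\chi\big(\mathsf P,\textstyle\bigwedge^j\mathrm{Ob}^\vee\big)=\displaystyle\int_{\mathsf P}c_{2n}(T^*_{\mathsf P})=d_{m-n}\,\chi_n.$$
The multiplicity of $\mathcal G$ along $\mathsf C$ is therefore $\sum_n\chi_nd_{m-n}$. This proves Proposition 4.2 and completes the proof of Theorem A. ∎

## 6. Verifying the dimension condition

Suppose that a family of surfaces $f(x_1,x_2,x_3,t)=0$ has a simultaneous resolution. Differentiating the equation along the resolution gives
$$\partial_tf\in J\cdot\mathcal O_{\tilde S},\qquad J=(\partial_1f,\partial_2f,\partial_3f).\tag{10}$$
Recall that $J\omega_S$ is generated by the forms $dx_a\wedge dx_{a'}$.

**Lemma 6.1.** *If all members of $|L|$ are integral, then $\dim\{b:g(b)=k\}\le k$.*

*Proof.* A simultaneous resolution exists near a general point $b$ of any component of this locus. By (10), the tangent space of the component, viewed in $T_bB=H^0(\omega_{S_b})$, consists of forms that are regular on $\tilde S_b$. ∎

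Now let $x$ be an isolated singular point of a surface $S$ in a smooth threefold. Choose a resolution with $\mathfrak m_x\mathcal O_{\tilde S}=\mathcal O(-D)$. Define ideals $\mathfrak a\subset\mathfrak c\subset\mathcal O_{S,x}$ by
$$\mathfrak c\,\omega_S=r_*\omega_{\tilde S},\qquad\mathfrak a\,\omega_S=r_*\omega_{\tilde S}(-D).$$

**Lemma 6.2.** *We have $\mathfrak a\ne\mathfrak c$. Every function whose pullback lies in $J\mathcal O_{\tilde S}$ belongs to $\mathfrak a$.*

*Proof.* Coordinates centred at $x$ are divisible by a local equation of $D$. Hence so are the forms $dx_a\wedge dx_{a'}$. This proves the second claim.

Since $-D$ is relatively nef, $R^1r_*\omega_{\tilde S}(-D)=0$. Hence
$$\dim\mathfrak c/\mathfrak a\ge\chi(\omega_{\tilde S}|_D)=-D^2-\chi(\mathcal O_D).$$
Here $-D^2=\operatorname{mult}_xS\ge2$. Also
$$\chi(\mathcal O_D)=1+\dim R^1r_*\mathcal O(-D)-\dim R^1r_*\mathcal O.$$
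A general element of $\mathfrak m_x$ gives a map $\mathcal O\to\mathcal O(-D)$ whose cokernel has support finite over $S$. So $R^1r_*\mathcal O$ surjects onto $R^1r_*\mathcal O(-D)$, and $\chi(\mathcal O_D)\le1$. ∎

*Proof of Theorem B.* In each family $\operatorname{Pic}X=\mathbb ZL$, so all members of $|L|$ are integral. The invariants are deformation invariant [Th], so we may take $X$ general. Write its equations as $f_j$, of degrees $d_j\ge2$.

**Step 1: the singularities are isolated.** The base locus of $|L|$ is cut out by the variables of weight one. It is empty except for $X_{10}$, $X_{6,4}$ and $X_{6,6}$, where it is a transverse intersection. So all members are smooth along the base locus, and the general member is smooth.

Along the singular locus of a member $\{x_0=0\}$, there is a unique relation $dx_0=\sum\lambda_jdf_j$. The $\lambda_j$ are sections of the negative bundles $\mathcal O(1-d_j)$ and have no common zero. So this locus contains no complete curve.

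**Step 2: a bound on tangent spaces.** Let $\mathcal P$ be the smooth parameter space of pairs consisting of general equations and any hyperplane. It suffices to show that an irreducible locally closed $\mathcal Z\subset\mathcal P$ on which $g=k<p$ has codimension greater than $p-k$. Condition (G) then holds for general $X$.

Suppose instead that $\operatorname{codim}\mathcal Z\le p-k$. Let $S$ be the surface at a general point of $\mathcal Z$. It has non-rational singular points, because $k<p$. Taking products over those points, put
$$Q=\prod\mathcal O_{S,x}/\mathfrak a,\qquad\bar Q=\prod\mathcal O_{S,x}/\mathfrak c.$$
Dehomogenize by a linear form that vanishes at none of them. Let $Q_d\subset Q$ be the image of the forms of degree $d$, so that $1\in Q_1\subset Q_2\subset\cdots$. The image $\bar Q_1$ of $Q_1$ in $\bar Q$ has dimension $p-k$.

First-order deformation of the singularities gives a linear map $T\mathcal P\to Q$. By (10) and Lemma 6.2, it kills $T\mathcal Z$. Its image therefore has dimension at most $p-k$.

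**Step 3: the contradiction.** The normal sheaf of $S$ surjects onto $T^1_S$. So for $d=\min d_j$, suitable variations of the equations show that the image of $T\mathcal P$ contains a unit multiple of $Q_d$. Thus
$$\dim Q_d\le\dim\bar Q_1\le\dim Q_1,$$
and $Q_d=Q_1$.

In every family except $X_{6,2}$, the degree $d$ exceeds all the weights. Then $Q_1$ is stable under multiplication by every variable, so $Q_1=Q$. This gives $\dim Q\le\dim\bar Q$, contradicting Lemma 6.2.

**Step 4: the family $X_{6,2}\subset\mathbb P(1^5,3)$.** This is a double cover $w^2=f$ of a smooth quadric threefold. Step 3 works with $d=6$, varying only the sextic, provided the hyperplane is transverse to the quadric at every non-rational point. So we check that points of tangency are rational singularities.

Off the branch locus, such a point is a node. On the branch locus, take local coordinates $(u,v,f)$ on the quadric. The surface is $\phi(u,v,w^2)=0$, where $\phi$ is a Morse function. The restriction of the Hessian of $\phi$ to $f=0$ has rank two or one.

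If the rank is two, the singularity is of type $A$. If it is one, choose $u,v$ so that the restriction is $u^2$. The cubic term on $u=0$ is then $avw^2+a'v^3$ with $a\ne0$. This is not a cube, so the singularity is of type $D$. ∎

*Proof of Corollary C.* By Proposition 3.4, the most polar power $q^{-c/24}$ occurs in $Z_0$ and in no other component. In (1), the coefficient of $Z_0$ is nonzero for every $\beta$. In the Rademacher expansion for vector-valued forms of negative weight [DMMV], this polar term therefore gives the unique dominant contribution. That contribution is asymptotic to a nonzero constant times a power of $m$ times $\exp(4\pi\sqrt{cm/24})$. ∎
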